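\documentclass[a4paper]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}
\renewcommand{\theproblem}{\Alph{problem}}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\El}{E}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Coin}{Coin}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\diag}{diag}

\title{The rank problem for finitely presented metabelian groups}
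\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no algorithm computes the minimal number of generators of a finitely presented metabelian group, even up to a bounded additive error. We also construct a finitely generated commutative ring over which the freeness of projective modules is undecidable.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finitely generated group. Its \emph{rank} $d(G)$ is the least size of a generating set. The largest rank of a finite quotient of $G$ is denoted by $d(\widehat G)$, and is a lower bound for $d(G)$. The \emph{rank problem} for a class of groups asks for an algorithm that computes $d(G)$ from a finite presentation of a group $G$ in that class.

This problem is unsolvable for hyperbolic groups \cite{BMS} and solvable for torsion-free word-hyperbolic Kleinian groups \cite{KW}. For nilpotent groups it reduces to the abelianisation. For polycyclic groups, Linnell and Warhurst \cite{LW} proved that $d(G)\le d(\widehat G)+1$. Kassabov and Nikolov \cite{KN} gave another proof and drew attention to the algorithmic question. By listing finite quotients and generating sets in parallel, one can therefore find the rank of a polycyclic group with an error of at most one.

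Finitely generated metabelian groups form the other classical family of soluble groups with a rich algorithmic theory. Their word, membership and conjugacy problems are solvable, and many of their standard subgroups can be computed; see \cite{BCR}. Noskov \cite{Nos} showed that $d(G)-d(\widehat G)$ is unbounded in this family. That rules out the method above, but leaves open whether some other method works. We study this question together with its counterpart in commutative algebra.

\begin{problem}\label{prob:A}
Given a finite presentation of a metabelian group $G$, compute $d(G)$.
\end{problem}

\begin{problem}\label{prob:B}
Given a finitely generated commutative ring and an idempotent matrix over it, decide whether the row space of the matrix is a free module.
\end{problem}

We know of no earlier solution to either problem. We show that both are unsolvable.

\begin{maintheorem}\label{thm:A}
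Let $E$ be a recursively enumerable set of positive integers and let $c\ge1$. There exist an integer $k$ and a computable sequence of finite presentations of metabelian groups $G_1,G_2,\dots$ such that
\[
d(G_m)=k+1\ \text{ if } m\in E,\qquad d(G_m)\ge k+1+c\ \text{ if } m\notin E.
\]
The groups $G_m$ are torsion-free and linear over $\mathbb C$, and they all have the same finite quotients.
\end{maintheorem}

Taking $E$ non-recursive and $c=2b+1$, we see that no algorithm solves Problem~\ref{prob:A} even with an error of at most $b$, for any constant $b$.

\begin{maintheorem}\label{thm:B}
There exists a finitely generated reduced commutative ring $R$ such that no algorithm decides whether the row space of a given idempotent matrix over $R$ is free. The same holds for stable freeness.
\end{maintheorem}

One step of our argument resembles Tertooy's work on twisted conjugacy in polycyclic-by-finite groups \cite{Ter}. There, double cosets are treated as twisted conjugacy classes, and a central subgroup is analysed through a difference homomorphism defined on a coincidence group. The central subgroups in \cite{Ter} are finitely generated, so this produces algorithms. Here we place an unsolvable word problem in the centre of a Steinberg group, and carry it to twisted conjugacy classes of matrices, then to projective modules, and finally to generating sets. The resulting maps between $K$-groups are the classical Mayer--Vietoris boundary maps of Milnor \cite{Mil}.

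Several other ingredients have earlier sources. The use of Euler operators to turn Diophantine equations into linear differential equations is well known; see \cite{DL,AP}. The nilpotent element with zero differential in Section~\ref{sec:nil} is taken from an example of Gabber \cite{MS}, and the logarithm used there goes back to Bloch \cite{Blo} and Maazen and Stienstra \cite{MSt}. Bounding ranks of bundles by exterior powers follows Atiyah \cite{Ati}. Pickel \cite{Pic} used projective modules to build metabelian groups with the same finite quotients, and the device that makes our groups finitely presented is Baumslag's \cite{Bau}.

Section~\ref{sec:prelim} collects the results we quote, and Section~\ref{sec:setup} sets up the twisted conjugacy tools. In Sections~\ref{sec:diff}--\ref{sec:groups} we encode the set $E$ successively in a differential operator, a nilpotent ideal, a projective module and a group. Section~\ref{sec:summary} summarises the construction.

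\section{Preliminaries}\label{sec:prelim}

All rings are commutative with identity, and all projective modules are finitely generated. A \emph{polynomial ring} is a ring $\ZZ[x_1,\dots,x_n]$. We write $\Omega_T$ for the module of K\"ahler differentials of a ring $T$ over $\ZZ$. The stable general linear, elementary and Steinberg groups are $\GL(T)$, $\El(T)$ and $\St(T)$. Thus $K_1(T)=\GL(T)/\El(T)$, and $K_2(T)$ is the kernel of $\St(T)\to\El(T)$. We write $K$-groups additively.

The set $E$ and the integer $c$ are fixed throughout. Every ring that we construct depends only on them, and the word \emph{computable} refers to dependence on $m$. Equality is decidable in a finitely generated ring. Hence inverse matrices, and expressions of elements in terms of given ring generators, can be found by exhaustive search.

\begin{theorem}[Davis--Putnam--Robinson--Matiyasevich \cite{Mat}]\label{thm:dprm}
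There is an integer polynomial $p$ in $n$ variables such that a positive integer $m$ lies in $E$ if and only if $p(m,\alpha_2,\dots,\alpha_n)=0$ for some non-negative integers $\alpha_2,\dots,\alpha_n$.
\end{theorem}

The following facts are standard. Parts (i)--(iv) can be found in \cite{Mil,Wei}, and (v) is the affine Horrocks theorem \cite[Thm.~3]{Qui}.

\begin{proposition}\label{prop:facts}
Let $T$ be a ring.
\begin{enumerate}
\item[(i)] If $P$ is a polynomial ring, then $K_1(P)$ and $K_2(P)$ have order $2$.
\item[(ii)] The group $K_2(T)$ is central in $\St(T)$. For an ideal $J$, the map $\St(T)\to\St(T/J)$ is onto, and its kernel is the normal closure of the generators $x_{ij}(a)$ with $a\in J$.
\item[(iii)] Sending a projective module $X$ to multiplication by $t$ on $X[t,t^{-1}]$ defines an injective homomorphism $\beta\colon K_0(T)\to K_1(T[t,t^{-1}])$.
\item[(iv)] If $T$ is noetherian, then every stably free module of rank greater than the Krull dimension of $T$ is free.
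\item[(v)] If $X$ is a projective $T[t]$-module and $X[1/f]$ is free for some monic $f\in T[t]$, then $X$ is free.
\end{enumerate}
\end{proposition}

If $1-ab$ is a unit of $T$, the \emph{Dennis--Stein symbol} $\langle a,b\rangle\in K_2(T)$ is defined by a fixed word in generators $x_{12}(\cdot)$ and $x_{21}(\cdot)$, whose entries are polynomials in $a$, $b$ and $(1-ab)^{-1}$. We use the sign convention of \cite[III.5.11]{Wei}.

\begin{theorem}[{Maazen--Stienstra \cite{MSt}; see \cite[Thm.~III.5.11.1]{Wei}}]\label{thm:ms}
Let $I$ be a nilpotent ideal of a ring $S$ such that $S\to S/I$ splits. The kernel $K_2(S,I)$ of $K_2(S)\to K_2(S/I)$ is the abelian group generated by the symbols $\langle a,b\rangle$ with $a\in I$ or $b\in I$, subject to the relations
\begin{align}
\langle a,b\rangle&=-\langle b,a\rangle,\tag{D1}\\
\langle a,b\rangle+\langle a,b'\rangle&=\langle a,b+b'-abb'\rangle &&(a\in I\text{ or }b,b'\in I),\tag{D2}\\
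\langle a,bb'\rangle&=\langle ab,b'\rangle+\langle ab',b\rangle &&(a,\ b\text{ or }b'\in I).\tag{D3}
\end{align}
\end{theorem}

For a homomorphism $\chi\colon Q\to\mathbb R$, let $Q_\chi$ be the monoid $\{q\in Q\mid\chi(q)\ge0\}$.

\begin{theorem}[Bieri--Strebel \cite{BS}]\label{thm:bs}
Let $Q$ be a finitely generated abelian group and $V$ a finitely generated $\ZZ Q$-module. Suppose that, for every non-zero $\chi\colon Q\to\mathbb R$, the module $V$ is finitely generated over $\ZZ Q_\chi$ or over $\ZZ Q_{-\chi}$. Then $Q\ltimes V$ is finitely presented.
\end{theorem}

\section{Setup and tools}\label{sec:setup}

We will pass the following property from one abelian group to the next.

\begin{definition}
A sequence $(z_m)_{m\ge1}$ in an abelian group \emph{detects} $E$ if $z_m=0$ for $m\in E$, and $z_m$ has infinite order for $m\notin E$.
\end{definition}

A homomorphism with finite kernel preserves this property. We obtain such homomorphisms from twisted conjugacy. Given homomorphisms $\varphi,\psi\colon H\to G$, the elements $g$ and $\varphi(h)^{-1}g\psi(h)$ are called \emph{twisted conjugate}. For a normal subgroup $Z$ of $G$ we put
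\[
\Coin_Z(\varphi,\psi)=\{h\in H\mid \varphi(h)^{-1}\psi(h)\in Z\}.
\]
As in \cite[Sec.~4]{Ter}, if $Z$ is central then $\delta(h)=\varphi(h)^{-1}\psi(h)$ defines a homomorphism $\Coin_Z(\varphi,\psi)\to Z$.

\begin{definition}
Let $T$ be a finitely generated ring. Choose a polynomial ring $P$ and a surjection $P\to T$, $f\mapsto\bar f$, with kernel $J$. The \emph{double} of $T$ is
\[
\D(T)=\{(f,g)\in P\times P\mid \bar f=\bar g\}.
\]
\end{definition}

The double is reduced. It is generated by the diagonal copy of $P$ and the elements $(0,a)$, where $a$ runs through generators of $J$. It is therefore a finitely generated ring.

\begin{lemma}\label{lem:k2k1}
There is a homomorphism $K_2(T)\to K_1(\D(T))$ with finite kernel, given as follows. Lift $\kappa\in K_2(T)$ to $\St(P)$, let $g\in\El(P)$ be the image of the lift, and take the class of $(1,g)$.
\end{lemma}

\begin{proof}
Let $\varphi,\psi\colon\St(P)\times\St(P)\to\St(T)$ be induced by the two projections, and put $C=\Coin_{K_2(T)}(\varphi,\psi)$. By Proposition~\ref{prop:facts}(ii), the difference map $\delta\colon C\to K_2(T)$ is a surjective homomorphism. If $(w_1,w_2)\in C$, then the images $g_1,g_2\in\El(P)$ agree modulo $J$. So $(g_1,g_2)\in\GL(\D(T))$, and we obtain a homomorphism $\pi\colon C\to K_1(\D(T))$.

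The kernel of $\delta$ is generated by the pairs $(w,w)$ and $(1,x_{ij}(a))$ with $a\in J$, again by Proposition~\ref{prop:facts}(ii). These map into $\El(\D(T))$. Hence $\pi$ factors through $\delta$, and the induced map is the one in the statement.

Suppose that $\pi(w_1,w_2)=0$. Lift $(g_1,g_2)$ to $\St(\D(T))$. The two projections of the lift form a pair $(w_1',w_2')\in\ker\delta$ with $w_i\in w_i'K_2(P)$. Thus $\delta(w_1,w_2)$ lies in the image of $K_2(P)$, which is finite.
\end{proof}

For $h\in\GL_r(T)$, consider the $\D(T)$-module
\[
X(h)=\{(a,b)\in P^r\times P^r\mid \bar a h=\bar b\}.
\]
Milnor \cite[\S\S2--4]{Mil} proved that $X(h)$ is projective, and that its base change along either projection $\D(T)\to P$ is $P^r$. In particular it has constant rank $r$. He also proved that every projective module is recovered from its two base changes and their identification over $T$. It follows that the isomorphism classes of the modules $X(h)$ are the twisted conjugacy classes of the two natural maps $\GL_r(P)\times\GL_r(P)\to\GL_r(T)$. It also follows that
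\begin{equation}\label{eq:functor}
X(h)\otimes X(h')\cong X(h\otimes h'),\qquad \ext^iX(h)\cong X(\ext^ih).
\end{equation}

\begin{lemma}\label{lem:k1k0}
The rule $\partial[h]=[X(h)]-r$ defines a homomorphism $\partial\colon K_1(T)\to K_0(\D(T))$ with finite kernel. The product of any two elements of its image is zero. Moreover, an idempotent matrix of size $2r$ with row space isomorphic to $X(h)$ can be computed from $h$.
\end{lemma}

\begin{proof}
By \cite[Thm.~3.3]{Mil}, the map $\partial$ is a homomorphism whose kernel is the image of $K_1(P)\oplus K_1(P)$, and this is finite. If $h$ and $h'$ have sizes $r$ and $r'$, then $[h\otimes h']=r'[h]+r[h']$. So \eqref{eq:functor} gives
\[
(r+\partial[h])(r'+\partial[h'])=rr'+r'\partial[h]+r\partial[h'],
\]
that is, $\partial[h]\,\partial[h']=0$.

The matrix $\diag(h,h^{-1})$ is a product of elementary matrices, so we can lift it to some $w\in\GL_{2r}(P)$. Put $e_0=\diag(1_r,0_r)$. Then $e=(w^{-1}e_0w,e_0)$ is an idempotent over $\D(T)$, and $(a,b)\mapsto((a,0)w,(b,0))$ maps $X(h)$ isomorphically onto its row space.
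\end{proof}

\section{Differential operators}\label{sec:diff}

This section encodes $E$ in a differential operator of a special shape.

\begin{proposition}\label{prop:pfaff}
There exist a polynomial ring $B=\ZZ[x_1,\dots,x_n,y]$, a $B$-module $N$ with generators $\nu_1,\dots,\nu_L$, and an element $\nu_*\in N$ with the following property. In the cokernel of the additive map
\[
\Pi\colon B^L\to N\otimes_B\Omega_B,\qquad (a_1,\dots,a_L)\mapsto\sum_l\nu_l\otimes\dd a_l,
\]
the classes of the elements $\omega_m=x_1^m\nu_*\otimes\dd y$ detect $E$.
\end{proposition}

We first do this with an unrestricted first-order operator. Put $A=\ZZ[x_1,\dots,x_n]$ and $\partial_i=\partial/\partial x_i$.

\begin{lemma}\label{lem:first}
There exist an $A$-module $M$, a finite set $\Delta$ with a distinguished element $0$, and elements $\mu_\gamma,\mu_{\gamma,i}\in M$ such that the operator
\[
\LL\colon A^\Delta\to M,\qquad \LL(f)=\sum_{\gamma\in\Delta}\Bigl(f_\gamma\mu_\gamma+\sum_{i=1}^n(\partial_if_\gamma)\mu_{\gamma,i}\Bigr)
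\]
has the following properties. If $m\in E$, then $x_1^m\mu_0$ lies in the image of $\LL$. If $jx_1^m\mu_0$ lies in the image for some integer $j\ne0$, then $m\in E$.
\end{lemma}

\begin{proof}
Let $p$ be as in Theorem~\ref{thm:dprm}, with coefficients $p_\gamma$. After multiplying $p$ by its first variable, we may assume that its constant term is zero. Let $\Delta$ be the set of multi-indices $\gamma$ with $|\gamma|\le\deg p$, and let $\mathbf e_i$ denote the $i$-th unit multi-index. We take the components of $\LL(f)$ to be
\[
f_{\gamma+\mathbf e_i}-x_i\partial_if_\gamma\quad(|\gamma|<\deg p,\ 1\le i\le n),\qquad
\sum_\gamma p_\gamma f_\gamma,\qquad f_0(x_1,1,\dots,1).
\]
Thus $M$ is the direct sum of a free $A$-module and $\ZZ[x_1]$, on which $x_2,\dots,x_n$ act as the identity. The unknown $f_0$ occurs undifferentiated only in the last component, so $\mu_0=(0,\dots,0,1)$.

Put $\vartheta_i=x_i\partial_i$. The equation $\LL(f)=jx_1^m\mu_0$ says that
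\[
f_\gamma=\vartheta^\gamma f_0\ \text{ for all }\gamma,\qquad p(\vartheta)f_0=0,\qquad f_0(x_1,1,\dots,1)=jx_1^m.
\]
Now $p(\vartheta)x^\alpha=p(\alpha)x^\alpha$. If $p(\alpha)=0$ and $\alpha_1=m$, then $f_0=x^\alpha$ gives a solution with $j=1$. Conversely, in any solution the exponent of every monomial of $f_0$ is a zero of $p$. If $j\neq0$, one of these exponents has first entry $m$.
\end{proof}

An extra variable now removes the undifferentiated terms.

\begin{proof}[Proof of Proposition~\ref{prop:pfaff}]
Put $B=A[y]$, and let $y$ act as zero on $M$. Let $(\varepsilon_\gamma)$ be the standard basis of $B^\Delta$. We take $N$ to be the submodule of $B^\Delta\oplus M$ generated by
\[
\nu_\gamma=(\varepsilon_\gamma,0),\qquad
\nu_{\gamma,0}=(y\varepsilon_\gamma,\mu_\gamma),\qquad
\nu_{\gamma,i}=(yx_i\varepsilon_\gamma,\ x_i\mu_\gamma+2\mu_{\gamma,i}),
\]
for $\gamma\in\Delta$ and $1\le i\le n$. These elements, suitably numbered, are $\nu_1,\dots,\nu_L$. The module $N$ contains $\nu_*=(0,2\mu_0)$. Since $\Omega_B$ is free, we may test equations in $(B^\Delta\oplus M)\otimes_B\Omega_B$.

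Denote the corresponding unknowns by $a_\gamma,b_{\gamma,0},b_{\gamma,i}\in B$. The equation $\Pi(a,b)=j\omega_m$ consists of
\begin{gather}
\dd a_\gamma+y\,\dd b_{\gamma,0}+\sum_iyx_i\,\dd b_{\gamma,i}=0\qquad(\gamma\in\Delta),\label{eq:free}\\
\sum_\gamma\Bigl(\mu_\gamma\otimes\bigl(\dd b_{\gamma,0}+\sum_ix_i\,\dd b_{\gamma,i}\bigr)+2\sum_i\mu_{\gamma,i}\otimes\dd b_{\gamma,i}\Bigr)=2jx_1^m\mu_0\otimes\dd y.\label{eq:tors}
\end{gather}
Put $g_\gamma=a_\gamma+yb_{\gamma,0}+\sum_iyx_ib_{\gamma,i}$. Then \eqref{eq:free} is equivalent to
\begin{equation}\label{eq:grad}
\frac{\partial g_\gamma}{\partial y}=b_{\gamma,0}+\sum_ix_ib_{\gamma,i},\qquad \partial_ig_\gamma=yb_{\gamma,i}\quad(1\le i\le n).
\end{equation}

Suppose that we have a solution with $j\ne0$, and let $f_\gamma\in A$ be the coefficient of $y^2$ in $g_\gamma$. By \eqref{eq:grad}, the coefficient of $y$ in $b_{\gamma,0}+\sum_ix_ib_{\gamma,i}$ is $2f_\gamma$, and the coefficient of $y$ in $b_{\gamma,i}$ is $\partial_if_\gamma$. As $yM=0$, the $\dd y$-component of \eqref{eq:tors} reads $\LL(2f)=2jx_1^m\mu_0$. Hence $m\in E$.

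Conversely, let $m\in E$ and $\LL(f)=x_1^m\mu_0$. Put
\[
a_\gamma=-y^2f_\gamma,\qquad b_{\gamma,0}=y\Bigl(2f_\gamma-\sum_ix_i\partial_if_\gamma\Bigr),\qquad b_{\gamma,i}=y\,\partial_if_\gamma.
\]
Then $g_\gamma=y^2f_\gamma$, so \eqref{eq:grad} holds. The $\dd y$-component of \eqref{eq:tors} holds with $j=1$ by the same calculation as before. The other components are multiples of $y$ and so vanish. Thus $\omega_m$ lies in the image of $\Pi$.
\end{proof}

\section{Nilpotent ideals}\label{sec:nil}

Next we move the sequence $(\omega_m)$ into the centre of a Steinberg group.

\begin{proposition}\label{prop:k2}
There exist a finitely generated ring $S$ and a computable sequence of Dennis--Stein symbols $\kappa_m\in K_2(S)$ which detects $E$.
\end{proposition}

We keep the notation of Proposition~\ref{prop:pfaff}. Let $P=B[u_1,v_1,\dots,u_L,v_L]$, let $\mm$ be the ideal generated by the new variables, and put
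\[
F_l=u_l^2v_l^2+u_l^5+v_l^5.
\]
Let $J_0$ be the ideal generated by $\mm^6$ and, for all $l$, by
\[
\mm F_l,\qquad \frac{\partial F_l}{\partial u_l}=2u_lv_l^2+5u_l^4,\qquad \frac{\partial F_l}{\partial v_l}=2u_l^2v_l+5v_l^4.
\]
Since $\mm F_l\subseteq J_0$, the set
\[
J=J_0+\Bigl\{\sum_lb_lF_l\ \Big|\ b_l\in B,\ \sum_lb_l\nu_l=0\Bigr\}
\]
is an ideal. We define $S=P/J$ and $I=\mm/J$. Then $S=B\oplus I$ and $I^6=0$, so Theorem~\ref{thm:ms} applies. There is a $B$-linear map $\iota\colon N\to I^4$ with $\iota(\nu_l)=F_l$, and $I\iota(N)=0$.

We construct a homomorphism from $\coker\Pi$ to $K_2(S,I)$, and then a rational left inverse for it.

\begin{lemma}\label{lem:into}
There is a homomorphism $\Phi\colon\coker\Pi\to K_2(S,I)$ which sends the class of $\nu\otimes\dd b$ to $\langle\iota(\nu),b\rangle$, for all $\nu\in N$ and $b\in B$.
\end{lemma}

\begin{proof}
By (D1) and (D2), every symbol with a zero entry vanishes. Let $z\in\iota(N)$, so that $zI=0$. By (D2), the map $\langle z,\cdot\rangle$ is additive on $I$. By (D3) it vanishes on products of two elements of $I$, hence on $I^2$. For $b,b'\in B$, two applications of (D2) now give
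\[
\langle z,b\rangle+\langle z,b'\rangle=\langle z,b+b'-zbb'\rangle=\langle z,b+b'\rangle+\langle z,-zbb'\rangle=\langle z,b+b'\rangle.
\]
The symbol $\langle z,b\rangle$ is also additive in $z$, by (D1), (D2) and $\iota(N)^2=0$. The group $N\otimes_B\Omega_B$ is the quotient of $N\otimes_\ZZ B$ by the Leibniz relations, and these hold by (D3). So the formula defines a homomorphism on $N\otimes_B\Omega_B$.

It remains to show that $\langle a,F_l\rangle=0$ for $a\in B$. We drop the index $l$. Repeated use of (D3) gives
\[
\langle a,u^2v^2\rangle=2\langle auv^2,u\rangle+2\langle au^2v,v\rangle,\qquad
\langle a,u^5\rangle=5\langle au^4,u\rangle,\qquad
\langle a,v^5\rangle=5\langle av^4,v\rangle.
\]
Since $I^6=0$, the maps $\langle a,\cdot\rangle$, $\langle\cdot,u\rangle$ and $\langle\cdot,v\rangle$ are additive on $I^3$. Therefore
\[
\langle a,F\rangle=\langle a(2uv^2+5u^4),u\rangle+\langle a(2u^2v+5v^4),v\rangle=\langle0,u\rangle+\langle0,v\rangle=0.\qedhere
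\]
\end{proof}

\begin{lemma}\label{lem:log}
There is a homomorphism $\ell\colon K_2(S,I)\to(\Omega_S/\dd S)\otimes\QQ$ with
\[
\ell\langle a,b\rangle=\sum_{j\ge1}\frac1j\,a^jb^{j-1}\,\dd b.
\]
\end{lemma}

\begin{proof}
The sum is finite because $I$ is nilpotent. We check the relations of Theorem~\ref{thm:ms}. For (D1), we have $\ell\langle a,b\rangle+\ell\langle b,a\rangle=\sum_jj^{-2}\,\dd\bigl((ab)^j\bigr)$, which is exact. It follows that $\ell\langle a,b\rangle=\bigl(a^{-1}\log(1-ab)\bigr)\dd a$, where the coefficient denotes the series $-\sum_ja^{j-1}b^j/j$. Relation (D2) now follows from the identity
\[
(1-ab)(1-ab')=1-a(b+b'-abb').
\]
Relation (D3) holds term by term, by the Leibniz rule.
\end{proof}

\begin{lemma}\label{lem:back}
There is a homomorphism $\Psi\colon\Omega_S/\dd S\to\coker\Pi$ which sends the class of $\iota(\nu)\,\dd b$ to the class of $\nu\otimes\dd b$, for all $\nu\in N$ and $b\in B$.
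\end{lemma}

\begin{proof}
Define $B$-linear maps $\tau_l\colon P\to B$ by
\[
\tau_l(u_l^2v_l^2)=5,\qquad\tau_l(u_l^5)=\tau_l(v_l^5)=-2,
\]
and by sending all other monomials in the new variables to zero. Then $\tau_l(F_l)=1$, and $\tau_l(F_{l'})=0$ for $l'\ne l$.

We claim that $\tau_l(J_0)=0$. Clearly $\tau_l$ kills $\mm^6$, and it kills every monomial that involves a variable of index $l'\neq l$. It kills $\mm F_l$, because none of the three monomials above divides another. If $w$ is a monomial in the new variables, then $w(2u_lv_l^2+5u_l^4)$ involves one of these three monomials only when $w=u_l$. In that case its image is $2\cdot5+5\cdot(-2)=0$. The other partial derivative is treated symmetrically, and the claim follows.

Consequently the map $\tau\colon P\to N$ given by $\tau(f)=\sum_l\tau_l(f)\nu_l$ vanishes on $J$, and it sends $F_l$ to $\nu_l$. Define $\Omega_P\to N\otimes_B\Omega_B$ by
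\[
f\,\dd x_i\mapsto\tau(f)\otimes\dd x_i,\qquad f\,\dd y\mapsto\tau(f)\otimes\dd y,\qquad f\,\dd u_l\mapsto0,\qquad f\,\dd v_l\mapsto0.
\]
This map kills $J\Omega_P$. Each $\tau_l$ commutes with the partial derivatives in the variables of $B$, so $\dd f$ is sent to $\Pi(\tau_1(f),\dots,\tau_L(f))$. Since $\Omega_S/\dd S=\Omega_P/(J\Omega_P+\dd P)$, we obtain the required map $\Psi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:k2}]
For $z\in\iota(N)$ we have $z^2=0$, and so $\ell\langle z,b\rangle=z\,\dd b$. Hence $(\Psi\otimes\QQ)\circ\ell\circ\Phi$ is the natural map $\coker\Pi\to(\coker\Pi)\otimes\QQ$. Thus $\Phi$ sends elements of infinite order to elements of infinite order. By Proposition~\ref{prop:pfaff}, the symbols $\kappa_m=\Phi(\omega_m)=\langle x_1^m\iota(\nu_*),y\rangle$ detect $E$.
\end{proof}

\section{Projective modules}\label{sec:proj}

The tools of Section~\ref{sec:setup} turn the symbols $\kappa_m$ into projective modules. To get a large gap in Theorem~\ref{thm:A}, we also need those modules which are not free to require many extra generators.

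For a ring $T$, let $\lambda_s\colon K_0(T)\to1+sK_0(T)[[s]]$ be the homomorphism given by $\lambda_s[X]=\sum_i[\ext^iX]s^i$. The \emph{height} of $z\in K_0(T)$ is the least $i\ge0$ for which $(1+s)^i\lambda_s(z)$ is a polynomial of degree at most $i$, or infinity if there is no such $i$. This is usually called the $\gamma$-dimension. If $Y$ is projective of constant rank $i$, then $[Y]-i$ has height at most $i$.

\begin{proposition}\label{prop:modules}
There exist a ring $R$ which is a double, an integer $r$, and a computable sequence of idempotent matrices $e_m$ of size $2r$ over $R$ with the following properties. The row space $X_m$ of $e_m$ has constant rank $r$. If $m\in E$, then $[X_m]=r$ in $K_0(R)$. If $m\notin E$, then $r-[X_m]$ has height at least $c$.
\end{proposition}

For a finitely generated ring $T$, put $T^+=\D(T[t,t^{-1}])$ and
\[
\sigma=\partial\circ\beta\colon K_0(T)\to K_0(T^+).
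\]
By Proposition~\ref{prop:facts}(iii) and Lemma~\ref{lem:k1k0}, the map $\sigma$ has finite kernel, and products of elements of its image vanish. We write $\sigma^j$ for the composite of $j$ such maps, and apply these maps to power series coefficientwise. Put $\Theta=s\,\dd/\dd s$ and $\rho_s(z)=\Theta\lambda_s(z)/\lambda_s(z)$. Note that $\rho_s$ is additive.

\begin{lemma}\label{lem:lambda}
For all $z\in K_0(T)$ and $j\ge1$ we have $\lambda_s(\sigma^jz)=1+\sigma^j\bigl(\Theta^{j-1}\rho_s(z)\bigr)$.
\end{lemma}

\begin{proof}
First let $j=1$. Both sides turn sums into products, so we may assume that $z=[X]$, where $X\oplus X'=T^b$. Let $h\in\GL_b(T[t,t^{-1}])$ act as $t$ on $X$ and as the identity on $X'$. Then $[X(h)]=b+\sigma z$. The matrix $\ext^ih$ acts as $t^a$ on the summand $\ext^aX\otimes\ext^{i-a}X'$. So \eqref{eq:functor} gives
\[
[\ext^iX(h)]=\binom bi+\sigma\Bigl(\sum_aa\,[\ext^aX]\,[\ext^{i-a}X']\Bigr),
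\]
that is,
\[
\lambda_s[X(h)]=(1+s)^b+\sigma\bigl(\Theta\lambda_s[X]\cdot\lambda_s[X']\bigr).
\]
Dividing by $(1+s)^b=\lambda_s[X]\,\lambda_s[X']$, which has integer coefficients, we obtain $\lambda_s(\sigma z)=1+\sigma(\rho_s(z))$.

Since products in the image of $\sigma$ vanish, it follows that $\rho_s(\sigma z)=\sigma(\Theta\rho_s(z))$. The general case follows by induction on $j$.
\end{proof}

\begin{lemma}\label{lem:height}
If $z\in K_0(T)$ has infinite order, then $\sigma^cz$ has height at least $c$.
\end{lemma}

\begin{proof}
If a class $z'$ has height $i<\infty$, then $\lambda_s(z')=\sum_{j=0}^ib_j(1+s)^{-j}$ for some classes $b_j$. For $n\geq1$, the coefficient of $(-s)^n$ in this series is therefore a polynomial function of $n$ of degree less than $i$. Here and below we tensor $K_0$ with $\QQ$, which makes every $\sigma^j$ injective.

Write $\rho_s(z)=\sum_{n\ge1}a_n(-s)^n$, so that $a_1=-z\ne0$. By Lemma~\ref{lem:lambda}, the coefficient of $(-s)^n$ in $\lambda_s(\sigma^jz)$ is $n^{j-1}\sigma^j(a_n)$. The class $\sigma z$ lies in the image of $\partial$, so it has finite height. Taking $j=1$, we see that $n\mapsto a_n$ is a non-zero polynomial function. Hence $n\mapsto n^{c-1}\sigma^c(a_n)$ is a polynomial function of degree at least $c-1$, and $\sigma^cz$ has height at least $c$.
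\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:modules}]
Apply Lemma~\ref{lem:k2k1} to the symbols of Proposition~\ref{prop:k2}. By lifting the word that defines $\kappa_m$ letter by letter, we compute matrices $h_m\in\GL_2(\D(S))$ whose classes in $K_1(\D(S))$ detect $E$. Put $T_0=\D(\D(S))$. By Lemma~\ref{lem:k1k0}, the classes $z_m=[X(h_m)]-2\in K_0(T_0)$ detect $E$. Define $T_{j+1}=T_j^+$ and $R=T_c$.

Suppose that a class in $K_0(T_j)$ is given as $[X]-b$, where $X$ is the row space of an idempotent $e$ of size $2b$. Its image under $\beta$ is the class of $\diag(te+1-e,\ t^{-1}1_b)$, a matrix of size $3b$. By Lemma~\ref{lem:k1k0}, we can compute a description of the same kind for its image under $\sigma$, with $3b$ in place of $b$ and with a module of constant rank $3b$. After $c$ steps we obtain $e_m$ with $[X_m]-r=\sigma^cz_m$, where $r=2\cdot3^c$. This class is zero if $m\in E$. If $m\notin E$, we apply Lemma~\ref{lem:height} to $-z_m$.
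\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take $E$ non-recursive and $c=1$, and fix $k\ge r$ greater than the Krull dimension of $R$. If $m\in E$, then $X_m\oplus R^{k-r}$ is stably free, and hence free by Proposition~\ref{prop:facts}(iv). If $m\notin E$, then $[X_m]\ne r$, so this module is not stably free.
\end{proof}

\section{Metabelian groups}\label{sec:groups}

We now turn the modules $X_m$ into groups. For this we need a ring generated by units. Let $g_1,\dots,g_n$ generate the ring $R$ of Proposition~\ref{prop:modules}, where $n\geq1$. Let $R'$ be obtained from $R[t_1,\dots,t_n]$ by inverting the $4n$ elements
\[
t_i,\qquad t_i+1,\qquad t_i+g_i,\qquad t_i+g_i+1\qquad(1\le i\le n).
\]
Let $Q$ be free abelian with basis $q_1,\dots,q_{4n}$. Send this basis to the units above, with $q_1\mapsto t_1+1$. The resulting ring homomorphism $\ZZ Q\to R'$ is onto. Thus every $R'$-module $V$ defines a metabelian group $Q\ltimes V$, and its $Q$-invariant subgroups are its $R'$-submodules.

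\begin{lemma}\label{lem:inj}
The map $K_0(R)\to K_0(R')$ is injective. Hence it preserves heights.
\end{lemma}

\begin{proof}
We obtain $R'$ from $R$ in $n$ steps, each of which adjoins a variable and inverts a monic polynomial in it. By Proposition~\ref{prop:facts}(v), a projective module that is free after such a step was free before it. If $[X]-b$ maps to zero, then $X\oplus R^j$ becomes free of rank $b+j$ over $R'$ for some $j$. It is therefore free of that rank over $R$, and $[X]=b$. The second statement follows because exterior powers commute with base change.
\end{proof}

\begin{lemma}\label{lem:rank}
Let $V$ be an $R'$-module and let $j\ge4n$. The group $Q\ltimes V$ can be generated by $j$ elements if and only if $V$ can be generated by $j-1$ elements as a module.
\end{lemma}

\begin{proof}
Put $q_i=1$ for $4n<i\le j$. The element $q_1-1$ acts on $V$ as the unit $t_1$.

Suppose that $a_2,\dots,a_j$ generate $V$, and let $H=\langle q_1,q_2a_2,\dots,q_ja_j\rangle$. Then $H$ maps onto $Q$, so $H\cap V$ is a submodule. It contains the commutators $[q_ia_i,q_1]=t_1a_i$. Hence it equals $V$, and $H=Q\ltimes V$.

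Conversely, take a generating $j$-tuple of $Q\ltimes V$. All generating $j$-tuples of the free abelian group $Q$ are related by Nielsen moves. So we may assume that our tuple is $(q_1a_1,\dots,q_ja_j)$ with $a_i\in V$. Conjugation by $b\in V$ replaces $a_1$ with $a_1-t_1b$, so we may also assume that $a_1=0$. The tuple then lies in $Q\ltimes V_0$, where $V_0$ is the submodule generated by $a_2,\dots,a_j$. Hence $V_0=V$.
\end{proof}

\begin{lemma}\label{lem:fp}
For every $j\geq1$, the group $Q\ltimes(R')^j$ is finitely presented, torsion-free and linear over $\mathbb C$.
\end{lemma}

\begin{proof}
The basis of $Q$ splits into pairs $q,q'$ with $q'=1+q$ in $R'$. Let $\chi\colon Q\to\mathbb R$ be non-zero. For one of these pairs, the values of $\chi$ on $1,q,q'$ are not all equal. After replacing $\chi$ by $-\chi$ if necessary, the smallest of the three values is attained only once. Dividing by the element at which it is attained, we get a relation $1=\pm p_1\pm p_2$ in $R'$, with $p_1,p_2\in Q$ and $\chi(p_1),\chi(p_2)>0$. Multiplying repeatedly by this relation expresses any element of $Q$, in $R'$, as an integer combination of elements of $Q_\chi$. So $\ZZ Q_\chi$ maps onto $R'$, and Theorem~\ref{thm:bs} shows that the group is finitely presented.

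Since $R$ embeds in a product of two polynomial rings, $R'$ embeds in a product of two finitely generated fields of characteristic zero, and so in $\mathbb C\times\mathbb C$. Thus $R'$ is torsion-free as an additive group, and so is $Q\ltimes(R')^j$. This group embeds in the direct product of $Q$ and two copies of the affine group of $\mathbb C^j$, so it is linear.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Fix an integer $k$ greater than $r$, $4n$ and the Krull dimension of $R$. Put
\[
V_m=(X_m\oplus R^{k-r})\otimes_RR',\qquad G_m=Q\ltimes V_m,\qquad \Gamma=Q\ltimes(R')^{k+r}.
\]
The module $V_m$ is projective of constant rank $k$, and it is a direct summand of $(R')^{k+r}$. So $G_m$ embeds in $\Gamma$, and by Lemma~\ref{lem:fp} it is torsion-free and linear. The group $G_m$ is also the quotient of $\Gamma$ by the normal closure of the $2r$ rows of $1-e_m$, padded with zeros. Fix a finite presentation of $\Gamma$ and add these rows as relators. This gives a finite presentation of $G_m$ that is computable from $m$.

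If $m\in E$, then $V_m$ is free of rank $k$ by Propositions~\ref{prop:modules} and~\ref{prop:facts}(iv). Applying Lemma~\ref{lem:rank} with $j=k$ and $j=k+1$ gives $d(G_m)=k+1$.

Let $m\notin E$, and suppose that $G_m$ can be generated by $k+c$ elements. By Lemma~\ref{lem:rank}, we have $V_m\oplus Y\cong(R')^{k+c-1}$ for some projective module $Y$, necessarily of constant rank $c-1$. The image of $r-[X_m]$ in $K_0(R')$ is then $[Y]-(c-1)$, which has height at most $c-1$. This contradicts Proposition~\ref{prop:modules} and Lemma~\ref{lem:inj}. Hence $d(G_m)\ge k+1+c$.

Finally, every finite quotient of $G_m$ is a quotient of $Q\ltimes(V_m/\mathfrak aV_m)$ for some ideal $\mathfrak a$ of finite index in $R'$. A projective module of constant rank over a finite ring is free, so this group is isomorphic to $Q\ltimes(R'/\mathfrak a)^k$. The finite quotients of $G_m$ are therefore exactly those of the groups $Q\ltimes(R'/\mathfrak a)^k$, and these do not depend on $m$.
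\end{proof}

\section{Summary of the construction}\label{sec:summary}

The rings $S$, $R$ and $R'$ and the group $\Gamma$ are chosen once. On input $m$, the presentation of $G_m$ is produced as follows.
\begin{enumerate}
\item Write down the Steinberg word for $\kappa_m=\langle x_1^m\iota(\nu_*),y\rangle$ (Proposition~\ref{prop:k2}).
\item Lift it to obtain a matrix $h_m\in\GL_2(\D(S))$ (Lemma~\ref{lem:k2k1}).
\item Form an idempotent for the module $X(h_m)$ (Lemma~\ref{lem:k1k0}).
\item Apply $\sigma$ a total of $c$ times to obtain $e_m$ (Proposition~\ref{prop:modules}).
\item Add the rows of $1-e_m$ to the relators of $\Gamma$.
\end{enumerate}

All the groups $G_m$ have the same finite quotients as $Q\ltimes(R')^k$. This group has rank $k+1$, and so does $Q\ltimes(R'/\mathfrak a)^k$ for a maximal ideal $\mathfrak a$. The proof of Lemma~\ref{lem:rank} shows that the latter remains true if $Q$ is replaced by $Q/Q^j$, where $j$ is the order of the unit group of the finite field $R'/\mathfrak a$. Indeed, every generating $k$-tuple of $Q/Q^j$ is Nielsen equivalent to the standard one, because $k>4n$. Thus $d(\widehat{G_m})=k+1$ for every $m$, and the equality $d(G)=d(\widehat G)$ is itself undecidable for finitely presented metabelian groups.

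\end{document}
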